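\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\h}{\mathfrak h}
\newcommand{\bigO}{\mathcal O}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Outn}{\Out(F_n)}
\newcommand{\Autn}{\Aut(F_n)}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bk}{\mathbf k}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
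\newtheorem{remark}[theorem]{Remark}

\title[Betti numbers of the moduli space of graphs]{The Euler characteristic and the Betti numbers of the moduli space of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We expand the Euler characteristic of the moduli space of rank $n$ graphs, or equivalently of $\Outn$, to all orders as $n$ goes to infinity. We show that the total dimension of the rational cohomology exceeds the absolute value of the Euler characteristic by at most a polynomial factor. We then prove that the top cohomology group $H^{2n-3}(\Outn;\Q)$ alone has dimension $(n/e)^n\exp(\bigO(\log^4n))$.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space $\mathcal{MG}_n$ of metric graphs of rank $n$ is the quotient of Culler and Vogtmann's Outer space by $\Outn$ \cite{CV}. The space and the group have the same rational cohomology, and this vanishes above degree $2n-3$. Kontsevich described the same cohomology by his Lie graph complex and by the Lie algebra of symplectic derivations of a free Lie algebra \cite{Ko,CoVo}. All cohomology in this paper has coefficients in $\Q$.

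Write $e(\Outn)$ for the alternating sum of the Betti numbers and $\chi(\Outn)$ for the rational Euler characteristic. After determining the growth of the latter in \cite{BV1}, Borinsky and Vogtmann proved in \cite{BV2} that
\begin{equation}\label{eq:BV}
e(\Outn)\sim-e^{-\frac14}\left(\frac ne\right)^n\frac1{(n\log n)^2},
\end{equation}
with relative error $\bigO(\log\log n/\log n)$. This bounds the total odd-degree cohomology from below. It gives no upper bound, and it does not single out any degree.

Little is known about individual degrees. Kupers, Miller and Patzt recently showed that the Morita classes, which lie in degree $2n-4$ for even $n$, are nonzero (see the introduction of \cite{GVW}). In the top degree $2n-3$ the $\ell^2$-Betti number is positive \cite{GN}, and computer calculations give ordinary Betti numbers $1$, $3$ and $24$ for $n=7,8,9$ \cite{Ba,GVW}. We know of no earlier proof that $H^{2n-3}(\Outn)$ is nonzero for infinitely many $n$.

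In this paper we first replace Eq.~\eqref{eq:BV} by a complete asymptotic expansion, and then pass from the Euler characteristic to the Betti numbers. For $S>1$ let $w=w(S)$ be the solution of $(1+w)e^{-w}=1-S$ with $\pi<\operatorname{Im}w<2\pi$, and set
\[
v(x)=\frac1\pi\int_1^\infty S^{-x-\frac12}\,\frac{\operatorname{Im}w}{|w|^2}\,\mathrm dS .
\]
We will see that the derivatives of this function satisfy
\begin{equation}\label{eq:v}
v^{(q)}(x)\sim\frac{(-1)^q\,q!}{x^{q+1}\log^2x}\quad\text{as }x\to\infty,\text{ for each }q\ge0 .
\end{equation}

\begin{theorem}\label{thm:expansion}
There are effectively computable rational numbers $r_{p,q}$, beginning with $r_{0,0}=1$, $r_{1,0}=-\frac56$ and $r_{0,1}=0$, such that for every $P\ge1$
\[
e(\Out(F_{n+1}))=-\frac{e^{-\frac14}}{\sqrt{2\pi}}\,\Gamma\Big(n+\frac12\Big)\bigg(\sum_{p+q<P}r_{p,q}\frac{v^{(q)}(n)}{n^p}+\bigO\Big(\frac{v(n)}{n^{P}}\Big)\bigg).
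\]
\end{theorem}

\begin{corollary}\label{cor:ratio}
$\displaystyle\frac{e(\Outn)}{\chi(\Outn)}=e^{-\frac14}\Big(1-\frac7{8n}+\bigO\Big(\frac1{n^2}\Big)\Big)$.
\end{corollary}

A formula of this shape, with $\frac{29}{32}$ in place of $\frac78$, was conjectured in \cite[Remark~4.6]{BV2} from the numerical data of \cite{BVer}. The corollary confirms the shape and corrects the constant.

Our second result says that the Euler characteristic measures the total size of the cohomology up to a factor $(1+o(1))(n\log n)^2$, and that almost all of the cohomology lies near the top degree.

\begin{theorem}\label{thm:upper}
As $n\to\infty$,
\[
\dim H^*(\Outn)\le\dim H^*(\Autn)\le\big(e^{-\frac14}+o(1)\big)\left(\frac ne\right)^n .
\]
For both groups, the cohomology in degrees at most $2n-4\log n$ has dimension $o(|e(\Outn)|)$.
\end{theorem}

Our main result is that the top degree by itself has essentially this size.

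\begin{theorem}\label{thm:top}
There is a constant $C$ such that for all sufficiently large $n$, both $H^{2n-3}(\Outn)$ and $H^{2n-2}(\Autn)$ have dimension at least
\[
\left(\frac ne\right)^n\exp(-C\log^4n).
\]
In particular, $\log\dim H^{2n-3}(\Outn)=n\log n-n+\bigO(\log^4n)$.
\end{theorem}

The natural sharp statement would be $\dim H^{2n-3}(\Outn)\sim|e(\Outn)|$. We do not prove this. Our results show that the two sides agree up to a factor $\exp(\bigO(\log^4n))$.

In Section~\ref{sec:small} we compute $H^*(\Autn)$ by a small complex, which is an algebraic counterpart of the Degree Theorem of Hatcher and Vogtmann \cite{HV}. Section~\ref{sec:formula} gives a formula for the size of this complex in terms of the generating functions of \cite{BV2}. Section~\ref{sec:asy} contains the asymptotic analysis and the proofs of Theorems~\ref{thm:expansion} and~\ref{thm:upper}. Theorem~\ref{thm:top} is proved in Section~\ref{sec:top}. The classes constructed there factor through the trace map of Enomoto and Satoh \cite{ES}. Morita, Sakasai and Suzuki found by computer that the class in rank $7$ factors through this map \cite{MSS}, and theirs is the closest earlier construction.

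Throughout, $C$ denotes a positive constant that may change from line to line.

\section{A small complex for \texorpdfstring{$\Autn$}{Aut(Fn)}}\label{sec:small}

\subsection{Lie graphs}

Let $V$ be a rational vector space with a symplectic form $(\,,)$ and a symplectic basis of \emph{letters} $b_i,b_i^*$, where $(b_i,b_i^*)=1$. We always take $\dim V$ large compared with the weights under consideration. Let $L$ be the free Lie algebra on $V$ and $T$ the tensor algebra, both graded by \emph{weight}, the number of letters. We regard $T$ as the enveloping algebra of $L$, with antipode $u\mapsto\bar u$ and adjoint action $\ad(u)$ on $L$.

Let $\h$ be the Lie algebra of weight-increasing derivations of $L$ that kill $\omega=\sum_i[b_i,b_i^*]$. It is the space of trivalent trees with at least three leaves, labeled by elements of $V$, modulo multilinearity, antisymmetry and the IHX relation. A tree $\xi$ acts on $V$ by $x\mapsto\sum_\ell(\ell,x)\,\xi_\ell$, where $\xi_\ell\in L$ is obtained by making the leaf $\ell$ the root.

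For a graded module $M$ over $\h$ and $\Sp=\Sp(V)$, let $\widehat C_m(M)$ be the weight $2m$ part of the Chevalley--Eilenberg complex $(\Lambda^*\h\otimes M)_{\Sp}$. Let $A_m(M)=H_0(\widehat C_m(M))$, which is the weight $2m$ part of $(M/\h M)_{\Sp}$. A \emph{tensor module} is a direct sum of Schur functors of $L$. The Poincar\'e--Birkhoff--Witt isomorphism
\begin{equation}\label{eq:PBW}
T^{\otimes t}\cong\bigoplus_{k\ge0}\Sym^k(L^{\oplus t})
\end{equation}
commutes with derivations of $L$, so $T^{\otimes t}$ is a tensor module.

By invariant theory $\widehat C_m(L^{\otimes k})$ is a graph complex (see \cite{CoVo}). Its generators are \emph{diagrams}. A diagram consists of $k$ rooted trees and some unrooted trees, with all leaves paired by \emph{chords}. A rooted tree may be a single letter. The ends of a chord are labeled $b_i$ and $b_i^*$, with a different $i$ for each chord. The degree is the number of unrooted trees. The differential is the signed sum of the contractions of those chords that join an unrooted tree to a different tree.

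The diagrams in which every connected component contains a root span a direct summand $C_m(M)$. This is defined for all tensor modules and for $M=V=L/[L,L]$, and
\begin{equation}\label{eq:vacuum}
\widehat C_m(M)=\bigoplus_{j}C_{m-j}(M)\otimes\widehat C_j(\Q),\qquad H_0(C_m(M))=A_m(M).
\end{equation}
We use three known facts, valid for $n\ge2$.
\begin{itemize}
\item[(K1)] $H^{2n-3}(\Outn)$ is isomorphic to the weight $2n-2$ part of $(\h/[\h,\h])_{\Sp}$ (\cite{Ko,CoVo}; see \cite[\S2]{MSS}).
\item[(K2)] The complex $C_n(V)$ of connected rank $n$ Lie graphs with one hair satisfies $H_i(C_n(V))\cong H^{2n-1-i}(\Autn)$ \cite[Theorem~11.1]{CKV}.
\item[(K3)] $H^i(\Outn)$ is a direct summand of $H^i(\Autn)$ (Kawazumi; see \cite{CHKV}).
\end{itemize}

\subsection{Removing a root}

\begin{proposition}\label{prop:acyclic}
If $M$ is a tensor module, then $C_m(M)$ has homology only in degree $0$. Moreover $A_m(L)=0$.
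\end{proposition}

\begin{proof}
We use induction on $m$. Taking summands, we may assume $M=L^{\otimes k}$. The cases $m=0$ and $k=0$ are trivial. Otherwise write $C_m(M)=K\oplus E\oplus E'$ according to the first rooted tree. In $K$ it is a single letter whose chord ends on a rooted tree. In $E$ it is a single letter whose chord ends on an unrooted tree. In $E'$ it has at least two letters.

The span $K$ is a subcomplex. The quotient by $K$ is the cone of the map $E\to E'$ that contracts the chord at the first root. This map is an isomorphism, because an unrooted tree with a marked leaf is the same thing as a rooted tree with at least two letters. So $K$ has the same homology as $C_m(M)$.

In a diagram of $K$, let $y$ be the first rooted tree. The rooted tree containing $y^*$ equals $\ad(u)y^*$ for a unique $u\in T$, and the differential acts on $u$ by derivations. Hence $K$ is a sum of $k-1$ copies of $C_{m-1}(L^{\otimes(k-2)}\otimes T)$, and is zero if $k=1$. By Eq.~\eqref{eq:PBW} the induction hypothesis applies.
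\end{proof}

\begin{theorem}\label{thm:small}
For $n\ge2$, the group $H^{2n-k}(\Autn)$ is isomorphic to the homology at $A_n(\Lambda^kL)$ of the complex
\[
\cdots\to A_n(\Lambda^4L)\to A_n(\Lambda^3L)\to A_n(\Lambda^2L)\to0
\]
induced by the Chevalley--Eilenberg differential of $L$.
\end{theorem}

\begin{proof}
Since $L$ is free, the sequence $\cdots\to\Lambda^2L\to L\to V\to0$ is exact. It stays exact after applying $\widehat C_n$. Its maps do not affect components without roots, so it also stays exact after applying $C_n$. By Proposition~\ref{prop:acyclic}, the resulting double complex identifies $H_{k-1}(C_n(V))$ with the homology at $A_n(\Lambda^kL)$. Now use (K2).
\end{proof}

\begin{remark}
Joining the $k$ roots gives a graph with a basepoint of valence $k$, so $2n-k$ is the degree in the sense of \cite{HV}. The cancellation of $E$ against $E'$ is modeled on the standard computation of the cohomology of Kontsevich's graph operad; see \cite{LV}.
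\end{remark}

\section{A formula for the size of the small complex}\label{sec:formula}

\subsection{Generating functions}

We recall what we need from \cite{BV2}. Put
\[
\widehat E=\sum_{n\ge0}\widehat e_n\hbar^n=\prod_{n\ge1}(1-\hbar^n)^{-e(\Out(F_{n+1}))},\qquad
\widehat T(\hbar)=\sum_{n\ge0}\widehat\chi_n\hbar^n=\exp\sum_{n\ge1}\chi(\Out(F_{n+1}))\hbar^n .
\]
Thus $\widehat e_1=1$ and $\widehat\chi_1=-\frac1{24}$. With $\mu$ the M\"obius function, let
\[
\bV=x_1+\frac{x_1^2}2-\frac{x_2}2-(1+x_1)\sum_{k\ge1}\frac{\mu(k)}k\log(1+x_k),
\]
and let $\bV_k$ be the result of the substitution $x_i\mapsto u^{ki}x_{ki}$. We set $\hbar=u^2$ and define
\begin{gather*}
\bF=\exp\sum_{k\ge1}\frac{\bV_k}{ku^{2k}},\qquad
\bW=-\sum_{k\ge2}\frac{\mu(k)}k\log(1+u^kx_k),\\
\bH=\exp\bigg(\sum_{k\ge2}\frac{\bV_k}{ku^{2k}}+\frac\bW2+\frac{e^{\bW}-1}{u^2}-\frac{x_2}2\bigg).
\end{gather*}
These are power series in $u$ whose coefficients are polynomials in the $x_k$.

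For a partition $\lambda=[1^{m_1}2^{m_2}\cdots]$ with $\ell(\lambda)$ parts, let $x^\lambda=\prod_kx_k^{m_k}$. Let $\eta_\lambda$ be the number of perfect matchings preserved by a permutation of cycle type $\lambda$, and let $\E$ be the linear map $x^\lambda\mapsto\eta_\lambda$. The formula of \cite[Corollary~3.5]{BV2} says that $\E$ is the expectation for independent Gaussian variables $x_k$ of variance $k$, with mean $1$ for even $k$ and mean $0$ for odd $k$. We write $\E_1$ for the expectation in $x_1$ alone. The following results are proved in \cite{BV2}.
\begin{itemize}
\item[(B1)] $\E\,\bF=\widehat E$ and $\E_1\bF=\widehat T(\hbar e^{-\bW})\,\bH$ (Proposition~3.12 and the derivation of Theorem~4.10).
\item[(B2)] For $r\ge0$ and partitions $\delta$ without parts of size $1$,
\[
\sum_{\delta'}\eta_{\delta\cup\delta'}\big|[u^rx^{\delta'}]\bH\big|\le C^{1+r+|\delta|}\,\Gamma\Big(\frac{\ell(\delta)}2+\frac{5r}{12}+\frac12\Big)\qquad\text{(Proposition~4.29)}.
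\]
\item[(B3)] $e^{\frac14}\,\widehat e_n\sim\widehat\chi_n\sim-\Gamma(n-\frac12)/(\sqrt{2\pi}\log^2n)$ (Theorem~4.2 and Proposition~4.3).
\end{itemize}

\subsection{Adding roots}

Define polynomials $f_\ell(\tau)$ by
\begin{equation}\label{eq:f}
\sum_{\ell\ge0}f_\ell(\tau)\hbar^\ell=\E_1\big[(1+ux_1)^{-\tau}\bF\big]\Big|_{x_2=x_3=\cdots=0}.
\end{equation}
By (B1), $f_\ell(0)=\widehat\chi_\ell$.

\begin{lemma}\label{lem:E1}
$\displaystyle\E_1\big[(1+ux_1)^{-\tau}\bF\big]=\bH\sum_{\ell\ge0}f_\ell(\tau)\,\hbar^\ell e^{-(\ell+\tau)\bW}$.
\end{lemma}

\begin{proof}
Let $s=\bW-\log(1+ux_1)$ and $g(\tau)=\E_1[e^{\tau s}\bF]$. We have $\partial_{x_1}\log\bF=x_1+s/u$. Apply the Gaussian identity $\E_1[\partial_{x_1}Y]=\E_1[x_1Y]$ to $Y=e^{\tau s}\bF$. The result is
\[
g'(\tau)=\hbar e^{-\bW}\,\tau\,g(\tau+1).
\]
This determines $g$ from $g(0)$, order by order in $u$. Setting $x_2=x_3=\cdots=0$ gives $f_\ell'(\tau)=\tau f_{\ell-1}(\tau+1)$. Therefore $\bH\sum_\ell f_\ell(\tau)(\hbar e^{-\bW})^\ell$ solves the same equation, and by (B1) it agrees with $g$ at $\tau=0$.
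\end{proof}

Fix $z\in[1,4]$ and an integer $t\ge1$, and let $a_m$ be one of the two sequences
\begin{equation}\label{eq:am}
\sum_kz^k\dim A_m\big(\Sym^k(L^{\oplus t})\big)\qquad\text{or}\qquad\sum_kz^k\dim A_m(\Lambda^kL),
\end{equation}
with $t=1$ in the second case. Put $\tau_k=\frac1k\sum_{j\mid k}\mu(k/j)\,t_j$, where $t_j=tz^j$ in the first case and $t_j=-(-z)^j$ in the second. Then $\tau_1=tz$ and $|\tau_k|\le4^kt$. Define polynomials $c_j(a)$ by
\begin{equation}\label{eq:c}
\sum_{j\ge0}c_j(a)\hbar^j=\E\Big[e^{-a\bW}\,\bH\prod_{k\ge2}(1+u^kx_k)^{-\tau_k}\Big].
\end{equation}
We also use this definition with $t=0$, meaning that all $\tau_k$ vanish. In that case (B1) gives
\begin{equation}\label{eq:ehat}
\widehat e_n=\sum_{j=0}^n\widehat\chi_{n-j}\,c_j(n-j).
\end{equation}

\begin{proposition}\label{prop:G}
We have $\widehat E\cdot\sum_ma_m\hbar^m=\sum_mG_m\hbar^m$, where
\[
G_m=\sum_{j=0}^mf_{m-j}(tz)\,c_j(m-j+tz).
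\]
\end{proposition}

\begin{proof}
Write characters of polynomial functors of $V$ in the power sums $p_k$, and put $p_k=-x_k$. The symmetric group acts on $(V^{\otimes2c})_{\Sp}$ by the permutation representation on matchings, twisted by the sign. So a permutation of type $\lambda$ has trace $(-1)^{\ell(\lambda)}\eta_\lambda$, and the dimension of a space of $\Sp$-coinvariants is obtained by applying $\E$ to the character.

We have $\ch L=-\sum_k\frac{\mu(k)}k\log(1+x_k)$. The kernel of the bracket $V\otimes L\to[L,L]$ is $\Sym^2V\oplus\h$, which gives $\ch\h=-\bV$. If $u$ marks the weight, it follows that $\sum_i(-1)^i\ch\Lambda^i\h=\bF$. Likewise the $z$-weighted character of the modules in Eq.~\eqref{eq:am} is
\[
\exp\Big(-\sum_{j,d\ge1}\frac{t_j\,\mu(d)}{jd}\log(1+u^{jd}x_{jd})\Big)=\prod_{k\ge1}(1+u^kx_k)^{-\tau_k}.
\]
So $\E[\bF\prod_k(1+u^kx_k)^{-\tau_k}]$ generates the $z$-weighted Euler characteristics of the complexes $\widehat C_m$. By Eq.~\eqref{eq:vacuum}, Proposition~\ref{prop:acyclic} and (B1) it equals $\widehat E\cdot\sum_ma_m\hbar^m$. Now apply Lemma~\ref{lem:E1}.
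\end{proof}

\section{Asymptotic behavior}\label{sec:asy}

\subsection{Estimates for \texorpdfstring{$f_\ell$ and $c_j$}{f and c}}

Set $\Gamma_\ell=\Gamma(\ell+\frac12)/\sqrt{2\pi}$. Then $\Gamma_\ell\sim(\ell/e)^\ell$, and
\begin{equation}\label{eq:gamma}
\ell^j\,\Gamma_{\ell-j}\le(2e)^j\,\Gamma_\ell\qquad(0\le j\le\ell).
\end{equation}
The first part of the next lemma is a version of the connection with the Lambert function that was found in \cite{BV1}, using work of Volkmer \cite{Vo}.

\begin{lemma}\label{lem:f}
\begin{enumerate}
\item $\widehat\chi_\ell=-\Gamma_\ell\,v(\ell)$ for $\ell\ge1$, and Eq.~\eqref{eq:v} holds.
\item $f_\ell(1)\sim\Gamma_\ell$.
\item If $m\ge3$, $\ell\le m$ and $1\le\tau\le m$, then $|f_\ell(\tau)|\le C^\tau\,\Gamma_\ell\,(m\log m/\tau)^{\tau-1}\log m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S(w)=1-(1+w)e^{-w}$. Substituting $1+ux_1=e^{-w}$ turns Eq.~\eqref{eq:f} into the Laplace expansion at $w=0$ of $(2\pi\hbar)^{-1/2}\int e^{(\tau-1)w}e^{-S/\hbar}\,\mathrm dw$. In the coordinate $\zeta=\sqrt{2S}=w+\cdots$, the coefficient of $\hbar^\ell$ is $(2\ell-1)!!\,[\zeta^{2\ell}]\,e^{(\tau-1)w}\frac{\mathrm dw}{\mathrm d\zeta}$. Hence
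\[
f_\ell(\tau)=\frac{\Gamma_\ell}{2\pi i}\oint e^{(\tau-1)w}S^{-\ell-\frac12}\,\mathrm dw
\]
for a small circle around $0$.

The double zero at $0$ is the only zero of $S$ with $|\operatorname{Im}w|<2\pi$. This is clear on the real axis. If $e^w=1+w$ with $w=\sigma+i\theta$ and $0<\theta<2\pi$, then $e^\sigma\sin\theta=\theta$ forces $\theta<\pi$ and $\sigma>0$, contradicting $1+\sigma=\theta\cot\theta<1$. So $\sqrt S$ is analytic in this strip, and it tends to $1$ as $\operatorname{Re}w\to+\infty$.

Along the curve $w=-1+\theta\cot\theta+i\theta$, $\pi<\theta<2\pi$, the real part of $w$ decreases from $+\infty$ to $-\infty$. On it $S=1-\frac\theta{\sin\theta}e^{1-\theta\cot\theta}$ is real, and it increases from $1$ to $\infty$ because $\mathrm dS=we^{-w}\mathrm dw$ does not vanish. This is the curve $w(S)$ of the introduction. We deform the circle to a contour made of this curve, its conjugate, and two vertical segments.

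For $\ell\ge1$ and $\tau\in\{0,1\}$, move the segments to $\pm\infty$. Their contributions tend to zero, except that the right one contributes $\Gamma_\ell$ when $\tau=1$. We obtain
\[
f_\ell(0)=\frac{\Gamma_\ell}\pi\int_1^\infty S^{-\ell-\frac12}\operatorname{Im}\frac1w\,\mathrm dS,\qquad
f_\ell(1)=\Gamma_\ell\Big(1+\frac1\pi\int_\pi^{2\pi}S^{-\ell-\frac12}\,\mathrm d\theta\Big).
\]
This gives (2) and the formula in (1). The function $\operatorname{Im}w/(\pi|w|^2)$ is bounded, and is asymptotic to $1/\log^2(S-1)$ as $S\to1$. Differentiating $v$ under the integral and substituting $S=e^{y/x}$ gives Eq.~\eqref{eq:v}.

For (3), put the segments at $\operatorname{Re}w=-2$ and $\operatorname{Re}w=\sigma$, where $e^\sigma=100\,m\log m/\tau$. On the right segment $|S|\ge1-(\sigma+8)e^{-\sigma}\ge1-\tau/(2m)$, and elsewhere $|S|\ge1$. So the integrand is at most $e^{(\tau-1)\sigma+2\tau}$ in absolute value, on a contour of length $\bigO(\log m)$.
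\end{proof}

\begin{lemma}\label{lem:c}
Let $t\ge0$. We have $c_0=1$, and the following hold.
\begin{enumerate}
\item $|c_j(a)|\le C^j(|a|+t+j)^j\,j^{-j/6}$ for all $j\ge1$ and $a\in\mathbb C$.
\item $c_j(a)=\sum_{d=0}^j\gamma_{j,d}\,a^{j-d}$, where $\sum_j\gamma_{j,d}\,y^{j-d}=\pi_d(y)\,e^{-y/2+y^2/4}$ for polynomials $\pi_d$ with $\pi_0=1$.
\item If $t=0$, then $\pi_d\in\Q[y]$ and $\pi_1(1)=\frac5{12}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The factor multiplying $\bH$ in Eq.~\eqref{eq:c} is $\prod_{k\ge2}(1+u^kx_k)^{q_k}$ with $|q_k|\le4^k(|a|+t)$. Put $D=|a|+t+j$. For $\delta=[2^{m_2}3^{m_3}\cdots]$ with $|\delta|\le2j$, the coefficient of $u^{|\delta|}x^\delta$ in this factor has absolute value at most
\[
\frac{4^{|\delta|}D^{\ell(\delta)}}{m_2!\,m_3!}\le C^jD^j\,j^{\ell(\delta)-j-m_2-m_3}.
\]
Here we used $\ell(\delta)\le j\le D$ and $j^m/m!\le e^j$. For $r=2j-|\delta|$, the bound in (B2) is at most $C^jj^{\ell(\delta)/2+5r/12}$. The total exponent of $j$ is
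\[
-\frac r{12}-\frac{m_2}2-m_3-\sum_{k\ge4}\frac{k-3}2\,m_k\le-\frac{r+|\delta|}{12}=-\frac j6 .
\]
There are at most $4^j$ partitions $\delta$, so (1) follows.

(2) Put $a=y/\hbar$ in Eq.~\eqref{eq:c}. Since $\bW=\frac12u^2x_2+\frac13u^3x_3-\frac14u^4x_2^2+\bigO(u^5)$, the argument of $\E$ becomes $e^{-yx_2/2}Y$. Here $Y=1+\bigO(u)$ is a series in $u$ whose coefficients are polynomials in $y$ and the $x_k$. Completing the square gives $\E[e^{-yx_2/2}Y]=e^{-y/2+y^2/4}\,\E'[Y]$, where under $\E'$ the mean of $x_2$ is changed to $1-y$. So we can take $\sum_d\pi_d\hbar^d=\E'[Y]$.

(3) Rationality is clear from this formula. When $t=0$,
\[
\log Y=(1-y)\frac{x_3}3\,u+\Big(\frac{2y-1}8x_2^2+\frac{x_2}4+\frac{x_2^3}{12}+\frac{x_2x_4}4+\frac{x_6}6\Big)u^2+\bigO(u^3).
\]
At $y=1$ the linear term vanishes, and $x_2$ has mean $0$ and variance $2$. So $\pi_1(1)=\frac28+\frac16=\frac5{12}$.
\end{proof}

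We also need the following case of a theorem of Bender \cite{Be}. Suppose $B=1+\sum_{n\ge1}\beta_n\hbar^n$, where $\beta_n$ is asymptotic to a nonzero multiple of $\Gamma(n-\frac12)/\log^2n$, and suppose $g$ is analytic at $1$. Then for every $P\ge1$
\begin{equation}\label{eq:bender}
[\hbar^n]\,g(B)=\sum_{j<P}\beta_{n-j}\,[\hbar^j]\,g'(B)+\bigO(\beta_{n-P}).
\end{equation}
By (B3) this applies to $\widehat E$ and to $\widehat T$.

\subsection{The expansion of the Euler characteristic}

\begin{proof}[Proof of Theorem~\ref{thm:expansion} and Corollary~\ref{cor:ratio}]
Take $t=0$. By Eq.~\eqref{eq:gamma} and Lemma~\ref{lem:c}(1), the $j$th term of Eq.~\eqref{eq:ehat} has absolute value at most $C^jj^{-j/6}\Gamma_n$ for $j\ge1$. So the terms with $j>\log n$ contribute less than $\Gamma_n$ times any negative power of $n$. By Lemma~\ref{lem:f}(1), the sum of the other terms is
\[
-\Gamma_n\sum_{d\le j\le\log n}\frac{\gamma_{j,d}}{n^d}\,\Pi_{j,d}\;v(n-j),\qquad
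\Pi_{j,d}=\Big(1-\frac jn\Big)^{j-d}\prod_{i=1}^j\Big(1-\frac{i-\frac12}n\Big)^{-1}.
\]
Cauchy's estimate on $|a|=j$ gives $|\gamma_{j,d}|\le C^jj^{d-j/6}$. Hence the terms with $d\ge P$ contribute $\bigO(\Gamma_nv(n)n^{-P})$.

For $d<P$ we expand $\Pi_{j,d}$ in powers of $1/n$, and $v(n-j)$ by Taylor's formula at $n$. The coefficient of $n^{-p}v^{(q)}(n)$ in the product is a rational polynomial in $j$. By Eq.~\eqref{eq:v}, the error made by keeping only the terms with $p+q<P$ is $\bigO((1+j)^{2P}v(n)n^{-P})$, uniformly for $j\le\log n$. These errors are summable against $|\gamma_{j,d}|$, and the sums over $j$ may be extended to infinity. For any rational polynomial $Q$, Lemma~\ref{lem:c} gives
\[
\sum_jQ(j)\gamma_{j,d}=Q(y\partial_y)\big(y^d\pi_d(y)e^{-y/2+y^2/4}\big)\Big|_{y=1}\in e^{-\frac14}\Q .
\]
So $\widehat e_n$ has an expansion of the form claimed in the theorem.

For the first terms, note that $\Pi_{j,0}=1-j^2/(2n)+\cdots$ and
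\[
\sum_j\gamma_{j,0}=e^{-\frac14},\quad\sum_jj\gamma_{j,0}=0,\quad\sum_jj^2\gamma_{j,0}=\tfrac12e^{-\frac14},\quad\sum_j\gamma_{j,1}=\tfrac5{12}e^{-\frac14}.
\]
The second identity shows that the term $v'(n)$ has coefficient zero. Since $\frac5{12}-\frac14=\frac16$, we get
\[
\widehat e_n=e^{-\frac14}\,\widehat\chi_n\Big(1+\frac1{6n}+\bigO(n^{-2})\Big).
\]

Finally, $e(\Out(F_{n+1}))=\sum_{d\mid n}\frac{\mu(d)}d[\hbar^{n/d}]\log\widehat E$, and the terms with $d>1$ are negligible to all orders. By Eq.~\eqref{eq:bender}, $[\hbar^n]\log\widehat E$ is a fixed integer combination of $\widehat e_n,\dots,\widehat e_{n-P+1}$, up to $\bigO(\widehat e_{n-P})$. Expanding each of these at $n$ gives the expansion in the theorem. With $\widehat e_1=1$ and $\widehat\chi_1=-\frac1{24}$, the case $P=2$ of Eq.~\eqref{eq:bender} reads
\[
e(\Out(F_{n+1}))=\widehat e_n\Big(1-\frac1n+\bigO(n^{-2})\Big),\qquad
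\chi(\Out(F_{n+1}))=\widehat\chi_n\Big(1+\frac1{24n}+\bigO(n^{-2})\Big).
\]
Thus $r_{1,0}=\frac16-1=-\frac56$, and the coefficient in the corollary is $-\frac56-\frac1{24}=-\frac78$.
\end{proof}

\subsection{The total dimension of the cohomology}

\begin{proposition}\label{prop:size}
For $m\ge4t$, both sequences in Eq.~\eqref{eq:am} satisfy
\[
a_m\le C^t\,\Gamma_m\,(m\log m/t)^{tz-1}\log m .
\]
If $t=z=1$, then $a_m\sim e^{-\frac14}\Gamma_m$.
\end{proposition}

\begin{proof}
For $1\le j\le\ell\le m$, Lemma~\ref{lem:c}(1) gives
\[
|c_j(\ell-j+tz)|\le C^j(\ell+5t)^jj^{-j/6}\le e^{5t}(C\ell)^jj^{-j/6}.
\]
Together with Lemma~\ref{lem:f}(3) and Eq.~\eqref{eq:gamma}, this shows that $|G_\ell|\le C^t\,\Gamma_\ell\,(m\log m/t)^{tz-1}\log m$ for all $\ell\le m$. If $t=z=1$, then Lemma~\ref{lem:f}(2) and dominated convergence give $G_m/\Gamma_m\to\sum_j\gamma_{j,0}=e^{-\frac14}$.

By Proposition~\ref{prop:G} it remains to divide by $\widehat E$. By Eq.~\eqref{eq:bender}, $[\hbar^j]\widehat E^{-1}=\bigO(\Gamma_{j-1})$ for $j\ge1$. Log-convexity of $\Gamma$ gives $\sum_{j=1}^m\Gamma_{j-1}\Gamma_{m-j}=\bigO(\Gamma_{m-1})$. Both statements follow.
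\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By (K3) it suffices to treat $\Autn$. Theorem~\ref{thm:small} gives $\dim H^{2n-k}(\Autn)\le\dim A_n(\Lambda^kL)$. The first claim is then Proposition~\ref{prop:size} with $z=1$. With $z=4$, the proposition bounds the sum over $k\ge4\log n$ by $C\,\Gamma_n\,n^{3-4\log4}\log^4n$. Since $4\log4>5$, this is $o(|e(\Outn)|)$ by Eq.~\eqref{eq:BV}.
\end{proof}

\section{The top-dimensional cohomology}\label{sec:top}

\subsection{Overview of the proof of Theorem~\ref{thm:top}}

A \emph{character} is an $\Sp$-invariant linear functional on $\h$ that vanishes on $[\h,\h]$. By (K1) we must find many characters of weight $2n-2$. In Section~\ref{sec:inv} we use the size of $A_m(T)$ to find many invariant functionals on $T^{\otimes(t+1)}$ with extra symmetries, for some $t=\bigO(\log m)$. In Section~\ref{sec:char} we turn each of them into a character. In Section~\ref{sec:test} we evaluate these characters on suitable trees. This recovers the original functional, up to error terms that lie in a much smaller space. The count is completed in Section~\ref{sec:end}.

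\subsection{Invariant functionals}\label{sec:inv}

Let $I_m(t)$ be the space of linear functionals on $T^{\otimes(t+1)}$ that are supported in weight $2m$ and invariant under the diagonal actions of $\Sp$, of $\h$, and of the inner derivations of $L$. We number the tensor slots $0,\dots,t$. Tensor powers of $T$ modulo inner derivations also occur as coefficients in the trace maps of Conant and Kassabov \cite{CK}.

We identify a functional $\phi$ with the polynomial function $\phi(e^{a_0}\otimes\cdots\otimes e^{a_t})$ of $a_0,\dots,a_t\in L$. Multiplication of functions is dual to the coproduct of $T$, and it makes $\bigoplus_mI_m(t)$ an integral domain. The component of $\phi$ of multidegree $\bk=(k_0,\dots,k_t)$ is its restriction to $\bigotimes_i\Sym^{k_i}L$.

Among the nonzero components of least total degree, we call the lexicographically largest multidegree \emph{leading}. Leading multidegrees add under multiplication. Suppose the least total degree is $k$, and consider tensors whose entries are products of Lie elements. Then $\phi$ vanishes if there are fewer than $k$ factors in all. If there are exactly $k$, then their order within each slot does not matter.

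We call $\phi$ \emph{sliding} if its value on group-like tensors $x_0\otimes\cdots\otimes x_t$ is unchanged by each of the substitutions $x_i\mapsto x_0x_i$ and $x_i\mapsto x_ix_0$ for $i\ge1$. It is then unchanged when $x_0$ is replaced in these substitutions by $x_0^s$, for integer $s$ and hence for all $s$. Differentiating in $s$ gives
\begin{equation}\label{eq:slide}
\phi(e^a\otimes u_1\otimes\cdots\otimes u_t)=0\quad\text{if some }u_i\in aT+Ta .
\end{equation}

We record a consequence of Proposition~\ref{prop:size} with $z=2$. If $s=\bigO(\log m)$, then for all $R$
\begin{equation}\label{eq:tail}
\sum_{r\ge R}\dim A_m\big(\Sym^r(L^{\oplus s})\big)\le2^{-R}\,m!\,\exp(\bigO(\log^2m)).
\end{equation}

\begin{proposition}\label{prop:U}
There is a constant $C$ with the following property. For all large $m_0$ and each $\varepsilon\in\{0,1\}$, there is a space $U\subset I_m(t)$ of sliding functionals, whose nonzero elements all have the same leading multidegree $\bk$, such that with $k=k_0+\cdots+k_t$:
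\begin{enumerate}
\item $2\le t\le C\log m_0$, \ $m_0-C\log m_0\le m\le m_0+2$, \ and $k\le C\log^2m_0$;
\item $\dim U\ge m_0!\exp(-C\log^2m_0)$;
\item $k+t$ is odd and $m+k_1+\cdots+k_t\equiv\varepsilon\pmod2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathfrak a\subset T$ be the ideal generated by $\omega$. For $b\in V$, the derivation given on $V$ by $x\mapsto[b,x]-(b,x)\omega$ kills $\omega$, so it lies in $\h$. It agrees with $\ad(b)$ on $T/\mathfrak a$. Hence a functional on $(T/\mathfrak a)^{\otimes(j+1)}$ that is invariant under $\h$ is also invariant under inner derivations.

The map $u_0\otimes\cdots\otimes u_j\mapsto u_0\omega u_1\cdots\omega u_j$ commutes with $\Sp$ and $\h$ and raises weight by $2j$. It maps $T^{\otimes(j+1)}$ onto $\mathfrak a^j$, and $(T/\mathfrak a)^{\otimes(j+1)}$ onto $\mathfrak a^j/\mathfrak a^{j+1}$. Taking coinvariants is right exact, so for every $J$
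\[
\dim A_{m_0}(T)\le\sum_{j<J}\dim I_{m_0-j}(j)+\dim A_{m_0-J}(T^{\otimes(J+1)}).
\]
By Proposition~\ref{prop:size} the left side is asymptotic to $e^{-\frac14}\Gamma_{m_0}$. For $1\le J\le m_0/9$, the same proposition and Eq.~\eqref{eq:gamma} bound the last term by $\Gamma_{m_0}(C\log m_0/J)^J\log m_0$. This is $o(\Gamma_{m_0})$ when $J$ is a large enough multiple of $\log m_0$. So for some $t=\bigO(\log m_0)$ and $m=m_0-t$ we have
\[
\dim I_m(t)\ge\frac{\Gamma_{m_0}}{C\log m_0}.
\]

The $2t$ substitutions in the definition of sliding act on $I_m(t)$ by commuting linear operators $\lambda$. Each satisfies $(\lambda-1)^{2m+1}=0$, because on $T^{\otimes(t+1)}$ the operator $\lambda-1$ strictly lowers the weight in slot $0$. Passing to the fixed space of one operator therefore divides the dimension by at most $2m+1$. There are at most $(2m+1)^{t+1}$ multidegrees. Filter the sliding functionals by leading multidegree, and choose a subspace that maps isomorphically onto the largest graded piece. This gives a space $U$ with a single leading multidegree and
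\[
\dim U\ge(2m+1)^{-3t-1}\dim I_m(t),
\]
which proves (2). Since $U$ embeds in the dual of $A_m(\Sym^k(L^{\oplus(t+1)}))$, Eq.~\eqref{eq:tail} gives $k=\bigO(\log^2m_0)$.

It remains to arrange (3) and $t\ge2$. For $a,a'\in L$, write $(a,a')$ for the pairing of their weight one parts. The Pfaffian of the pairings of $a_0,a_{t+1},a_{t+2},a_{t+3}$ is alternating in these four variables, so it is a sliding element of $I_2(t+3)$. Multiplying $U$ by it raises the sum of $m$ and the degrees outside slot $0$ by $5$. We do this if needed for the second congruence. Then we add at most three slots on which the functions do not depend, so that $t\ge2$ and $k+t$ is odd.
\end{proof}

\subsection{From functionals to characters}\label{sec:char}

Define $\kappa\colon T\otimes T\to T$ by $\kappa(ub,b'u')=(b,b')\,uu'$ for $b,b'\in V$, and let $\kappa$ vanish when either argument is a scalar. This is the Fox pairing used by Massuyeau and Turaev \cite{MT}.

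For $D\in\h$, write $Dx=\sum_{x'}J_{xx'}\,x'$, where $x,x'$ run over the letters and $J_{xx'}\in T$. Let $\dv D$ be the class of $\sum_xJ_{xx}$ in $T/[T,T]$. This is the trace of \cite{ES}, a form of the divergence of \cite{AT}. The next lemma is known, and we include the short proof.

\begin{lemma}\label{lem:known}
The pairing $\kappa$ commutes with the action of $\h$, and $\dv[D,D']=D\dv D'-D'\dv D$.
\end{lemma}

\begin{proof}
Let $a,a'\in T$ have no constant term, and put $\Delta(a,a')=D\kappa(a,a')-\kappa(Da,a')-\kappa(a,Da')$. Then $\Delta(a,a'u)=\Delta(a,a')u$. Since $\kappa(a,\omega)=-a$ and $D\omega=0$,
\[
0=\Delta(a,\omega)=\sum_i\big(\Delta(a,b_i)b_i^*-\Delta(a,b_i^*)b_i\big).
\]
Comparing last letters gives $\Delta=0$. For the second claim, the matrix of $[D,D']$ is $DJ'-D'J+J'J-JJ'$, and the trace of $J'J-JJ'$ lies in $[T,T]$.
\end{proof}

For $\Phi\in I_m(t)$ define a functional on $T$, using the iterated coproduct, by
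\begin{equation}\label{eq:psi}
\psi_\Phi(u)=\sum\Phi\big(u_{(0)}\otimes\kappa(u_{(1)},u_{(2)})\otimes\cdots\otimes\kappa(u_{(2t-1)},u_{(2t)})\big).
\end{equation}

\begin{proposition}\label{prop:char}
If $\Phi\in I_m(t)$ is sliding, then $\psi_\Phi\in I_{m+t}(0)$, and $Z_\Phi=\psi_\Phi\circ\dv$ is a character of weight $2(m+t)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:known}, $\psi_\Phi$ is invariant under $\Sp$ and $\h$. We have $\kappa(e^a,e^a)\equiv\kappa(a,a)$ modulo $aT+Ta$, so Eq.~\eqref{eq:slide} gives $\psi_\Phi(e^a)=\Phi(e^a\otimes\kappa(a,a)^{\otimes t})$. For $c\in L$,
\[
\kappa([c,a],a)+\kappa(a,[c,a])=[c,\kappa(a,a)]-a\,\kappa(c,a)+\kappa(a,c)\,a .
\]
The last two terms are killed by Eq.~\eqref{eq:slide}. So the invariance of $\Phi$ under $\ad(c)$ implies that of $\psi_\Phi$. In particular $\psi_\Phi$ vanishes on $[L,T]=[T,T]$, and $Z_\Phi$ is defined. It vanishes on brackets by Lemma~\ref{lem:known}.
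\end{proof}

Let $\xi\in\h$ be a tree labeled by letters. The map $\dv$ and each copy of $\kappa$ contract one pair of leaves. So $Z_\Phi(\xi)$ is a sum of terms indexed by tuples $(e_0,\dots,e_t)$ of disjoint pairs of leaves with dual labels, where $\dv$ contracts $e_0$ and the $i$th copy of $\kappa$ contracts $e_i$. Let $X$ be the subtree spanned by these $2t+2$ leaves. By a \emph{vertex} we always mean a trivalent vertex of $\xi$.

\begin{lemma}\label{lem:support}
If the term indexed by $(e_0,\dots,e_t)$ is nonzero, then
\begin{enumerate}
\item the $2t$ leaves of $e_1,\dots,e_t$ branch off the path between the two leaves of $e_0$ at $2t$ different vertices;
\item $X$ contains at least $2t+d$ vertices, where $d$ is the least total degree of $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A rooted tree with a chosen leaf $\ell$ equals $\ad(w)\ell$, where $w$ is, up to sign, the product of the branches along the path to $\ell$. In its expansion in $T$, the part that ends with this leaf is $w\ell$ and the part that begins with it is $\ell\bar w$. Therefore $e_0$ contributes $\pm(w-\bar w)$ to $\dv\xi$, where $w$ is the product of the branches along the path of $e_0$. Likewise a pair $\ell,\ell'$ contributes $(\ell,\ell')\,w_1\bar w_2$ to $\kappa(\ad(w_1)\ell,\ad(w_2)\ell')$.

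The coproduct in Eq.~\eqref{eq:psi} distributes the factors of $w$ among $2t+1$ places. Each of the last $2t$ places must receive a factor containing the leaf that is contracted there. This proves (1). After the contractions, $\Phi$ is evaluated on tensors whose factors are exactly the branches hanging off $X$. Of the vertices of $X$, exactly $2t$ are branch points of $X$, and each of the others carries one hanging branch. This proves (2).
\end{proof}

\subsection{Test trees}\label{sec:test}

Let $U\subset I_m(t)$ and $\bk$ be as in Proposition~\ref{prop:U}. Choose integers $R\ge2t+2$ and $N_1,\dots,N_t\ge2R$ such that the numbers $K_i=k_i+N_i$ are odd and $K_1<\cdots<K_t$. Put $N=\sum_iN_i$ and $K_0=k_0+N$. Since $k+t$ is odd, $K_0$ is odd as well.

The function $Q=\prod_{i=1}^t(a_0,a_i)^{N_i}$ is a sliding element of $I_N(t)$. For nonzero $\phi\in U$, the product $\Phi=\phi Q$ has leading multidegree $(K_0,\dots,K_t)$, of total degree $k+2N$.

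\begin{proposition}\label{prop:rank}
The linear map $\phi\mapsto Z_{\phi Q}$ on $U$ has rank at least
\[
\dim U-\sum_{i=1}^{t+1}(3t+2)^{2i}\sum_{r\ge R}\dim A_{m-i}\big(\Sym^r(L^{\oplus(t+1+2i)})\big).
\]
\end{proposition}

To prove this, split the symplectic basis so that $V=V'\oplus V''$ with both summands large. In $V''$ choose distinct pairs of dual letters: pairs $y_i,y_i^*$ for $0\le i\le t$, and $N_i$ \emph{marker} pairs of type $i$ for $1\le i\le t$. We call all of these the \emph{new} pairs.

Choose words $\alpha_i,\beta_i$ for $0\le i\le t$, each of length at least $R$, as follows. The word $\alpha_0\beta_0$ consists of all unstarred markers, each used once. For $i\ge1$, the word $\alpha_i\beta_i$ consists of the starred markers of type $i$, each used once. For $u=u_0\otimes\cdots\otimes u_t$ put
\[
g_i=\ad(u_i\alpha_i)y_i,\qquad g_i'=\ad(\beta_i)y_i^*,\qquad
w=\alpha_0\,u_0\,g_1\cdots g_t\,g_1'\cdots g_t'\,\beta_0 .
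\]
Let $\xi(u)\in\h$ be the tree $\ad(w)y_0^*$ with its root labeled $y_0$. It is linear in $u$.

Each of the $2t+2$ words $\alpha_i,\beta_i$ gives a \emph{tail} of $\xi(u)$. This is a path of at least $R$ vertices, each carrying a marker leaf, that ends in one of the leaves $y_i,y_i^*$. The last vertex of a tail is its \emph{tip}. We order the markers so that no marker pair has both of its leaves at tips. This is possible because only two unstarred markers lie at tips.

A \emph{test diagram} is a diagram $u$ of weight $2m$, with letters in $V'$, in which each $u_i$ is a product of $k_i$ rooted trees. For such $u$ write
\[
Z_\Phi(\xi(u))=Z^{0}(u)+Z^1(u)+\cdots+Z^{t+1}(u),
\]
where $Z^i$ collects the terms in which exactly $i$ of $e_0,\dots,e_t$ are chords of $u$.

\begin{lemma}\label{lem:main}
For every test diagram $u$, the number $Z^0(u)$ is a nonzero multiple of $\phi(u)$.
\end{lemma}

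\begin{proof}
If only new pairs are contracted, then $X$ contains no vertex inside the $k$ rooted trees of $u$. There are exactly $2t+k+2N$ other vertices. By Lemma~\ref{lem:support}(2), in a nonzero term $X$ contains all of them, and in particular all $2t+2$ tips. So exactly one contracted leaf lies at each tip. By our ordering of the markers, the contracted pairs are the pairs $y_i,y_i^*$.

By Lemma~\ref{lem:support}(1), the path of $e_0$ passes through all $2t$ branch points of $X$. So it joins $y_0$ or $y_1$ to $y_0^*$ or $y_t^*$. Since $t\ge2$, we get $e_0=\{y_0,y_0^*\}$. This pair contributes $w-\bar w$ to the divergence.

Consider the term $w$, and suppose the $i$th copy of $\kappa$ contracts $y_{\sigma(i)},y^*_{\sigma(i)}$ for a permutation $\sigma$. Put $w'=\alpha_0u_0$, $w''=\beta_0$ and $h_j=u_j\alpha_j\bar\beta_j$. The two orders of $g_j$ and $g_j'$ as arguments of $\kappa$ together give $h_j-\bar h_j$. A factor of $w'$ can go only to slot $0$ or to a first argument of $\kappa$. A factor of $w''$ can go only to slot $0$ or to a second argument. So the contribution is
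\[
\sum\Phi\Big(w'_{(0)}w''_{(0)}\otimes\bigotimes_{i=1}^tw'_{(i)}\big(h_{\sigma(i)}-\bar h_{\sigma(i)}\big)w''_{(i)}\Big)
=\Phi\Big(w''w'\otimes\bigotimes_{i=1}^t\big(h_{\sigma(i)}-\bar h_{\sigma(i)}\big)\Big).
\]
To check this equality, note that both sides are linear in $w'$ and in $w''$, so we may take these to be group-like. Then conjugate all slots by $w'^{-1}$ and use the sliding property.

The tensor on the right has $k+2N$ factors, so only the component of $\Phi$ of multidegree $(K_0,K_{\sigma(1)},\dots,K_{\sigma(t)})$ contributes. For $\sigma\ne\mathrm{id}$ this multidegree is lexicographically larger than the leading one, so the contribution is zero. For $\sigma=\mathrm{id}$ the order of the factors is irrelevant and $K_i$ is odd, so $h_i-\bar h_i$ may be replaced by $2h_i$. The same computation applies to $-\bar w$. It gives the same value, because $w$ has an odd number $K_0+2t$ of factors. Hence
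\[
Z^0(u)=\pm2^{t+1}\,(\phi Q)(u_0\alpha_0\beta_0\otimes\cdots\otimes u_t\alpha_t\beta_t).
\]

To evaluate $\phi Q$ we sum over all ways of dividing the factors between $\phi$ and $Q$. Call a chord \emph{thin of type $i$} if its ends are one-letter factors in slots $0$ and $i$. After applying an element of $\Sp(V')$ we may assume that the unstarred end of every thin chord is in slot $0$. Then $Q$ is nonzero only when it receives exactly $N_i$ thin chords of each type $i$ and nothing else, and in that case its value is $\prod_iN_i!$. What is left for $\phi$ is $u$, up to renaming chords and reordering factors. If $u$ has $d_i$ thin chords of type $i$, we conclude that
\[
Z^0(u)=\pm2^{t+1}\,\phi(u)\prod_{i=1}^t\frac{(N_i+d_i)!}{d_i!}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:error}
Let $1\le i\le t+1$. The functionals $\phi\in U$ for which $Z^i$ vanishes on all test diagrams form a subspace of codimension at most
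\[
(3t+2)^{2i}\sum_{r\ge R}\dim A_{m-i}\big(\Sym^r(L^{\oplus(t+1+2i)})\big).
\]
\end{lemma}

\begin{proof}
Choose $i$ further pairs of dual letters in $V''$, and call them \emph{auxiliary}. Let $B_i\subset T^{\otimes(t+1)}$ be spanned by the tensors of words of total weight $2m$ that contain each auxiliary letter once and otherwise only letters of $V'$. Cutting the words at the auxiliary letters identifies $B_i$ with a sum of $(t+1)(t+2)\cdots(t+2i)\le(3t+2)^{2i}$ copies of the weight $2(m-i)$ part of $T(V')^{\otimes(t+1+2i)}$.

For $u'\in B_i$, let $\epsilon(u')$ be the sum of those terms of $Z_\Phi(\xi(u'))$ in which the contracted pairs are the $i$ auxiliary pairs and $t+1-i$ new pairs. The functional $\epsilon$ depends linearly on $\phi$. For a test diagram $u$, the number $Z^i(u)$ is a sum of values $\epsilon(u')$, one for each set of $i$ chords of $u$, where $u'$ is obtained by relabeling these chords by the auxiliary pairs. So $\epsilon=0$ implies $Z^i=0$. It suffices to show that $\epsilon$ lies in a space of the stated dimension that does not depend on $\phi$.

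First, $\epsilon$ is obtained by forming products, coproducts and antipodes, deleting letters of $V''$, and applying $\Phi$. These operations commute with $\Sp(V')$. They also commute with the weight-increasing symplectic derivations of $L(V')$, which lie in $\h$ when extended by zero on $V''$. So on each summand of $B_i$, the functional $\epsilon$ is an element of the dual of $A_{m-i}(T^{\otimes(t+1+2i)})$.

Second, suppose the entries of $u'$ are products of the $2i$ auxiliary letters and of $r$ rooted trees with letters in $V'$. In any term of $\epsilon(u')$, the subtree $X$ contains no vertex inside these $r$ trees. There are $2t+2N+r+2i$ other vertices. At most $2t$ contracted leaves are new, so at least two tails contain no contracted leaf, and these tails are disjoint from $X$. Thus $X$ has at most $2t+2N+r+2i-2R$ vertices. If $r<R$, this is less than $2t+2N$, because $2i\le R$. By Lemma~\ref{lem:support}(2), $\epsilon(u')=0$.

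So $\epsilon$ vanishes on the summands $\Sym^r$ of Eq.~\eqref{eq:PBW} with $r<R$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Let $\phi\ne0$ lie in all $t+1$ subspaces of Lemma~\ref{lem:error}. Its component of multidegree $\bk$ is nonzero and $\Sp$-invariant, so $\phi(u)\ne0$ for some test diagram $u$. By Lemma~\ref{lem:main}, $Z_{\phi Q}(\xi(u))=Z^0(u)\ne0$. So the map is injective on the intersection of these subspaces.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:top}}\label{sec:end}

\begin{proof}[Proof for $\Outn$]
Let $m_0=n-\lceil C_2\log^3n\rceil$ and $R=\lceil C_1\log^2n\rceil$, for constants $C_1$ and $C_2$ to be chosen in this order. Take $U$ from Proposition~\ref{prop:U} with $\varepsilon\equiv n-1\pmod2$. By Eq.~\eqref{eq:tail}, the sum subtracted in Proposition~\ref{prop:rank} is at most $2^{-R}\,m_0!\exp(C\log^2n)$, where $C$ does not depend on $C_1$ or $C_2$ once $n$ is large. We fix $C_1$ so that this is at most $\frac12\dim U$.

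For $i<t$, define $N_i$ by $K_i=2(R+k+i)+1$. These $N_i$ are at least $2R$, and their sum is $\bigO(\log^3n)$. Define $N_t$ by the condition
\[
m+N+t=n-1 .
\]
Our choice of $\varepsilon$ gives $K_1+\cdots+K_t\equiv t\pmod2$, so $K_t$ is odd. If $C_2$ is large enough, then $N_t\ge2R$ and $K_t>K_{t-1}$. So Propositions~\ref{prop:char} and~\ref{prop:rank} apply, and the characters $Z_{\phi Q}$ have weight $2n-2$. By (K1),
\[
\dim H^{2n-3}(\Outn)\ge\tfrac12\dim U\ge\tfrac12\,m_0!\exp(-C\log^2n)\ge n!\exp(-\bigO(\log^4n)).
\]
The last sentence of the theorem follows from this and Theorem~\ref{thm:upper}.
\end{proof}

\begin{proof}[Proof for $\Autn$]
Let $I_m^\pm\subset I_m(0)$ consist of the functionals with $\psi(\bar u)=\pm\psi(u)$. These are the even and the odd polynomial functions. The image of $\dv$ lies in the span of the elements $w-\bar w$, so $\psi\circ\dv$ depends only on the odd part of $\psi$. The preceding proof therefore shows that $\dim I_m^-\ge m!\exp(-C\log^4m)$ for all large $m$. Multiplication by one fixed nonzero odd element is injective, so a bound of the same form holds for $I_m^+$.

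Let $\psi\in I_{n-1}^+$. For $a,a'\in L$ we have $\kappa(a',a)=-\overline{\kappa(a,a')}$. So $\psi\circ\kappa$ is antisymmetric and defines a functional on $A_n(\Lambda^2L)$. Since $\psi$ is even and vanishes on commutators,
\[
\psi\big(a_1\kappa(a_3,a_2)\big)=\psi\big(\kappa(a_2,a_3)a_1\big)=\psi\big(a_1\kappa(a_2,a_3)\big).
\]
Summing over cyclic permutations of the indices gives
\[
\sum\psi\big(\kappa([a_1,a_2],a_3)\big)=\sum\psi\big(a_1\kappa(a_2,a_3)-a_1\kappa(a_3,a_2)\big)=0 .
\]
So $\psi\circ\kappa$ vanishes on the image of $A_n(\Lambda^3L)$, and by Theorem~\ref{thm:small} it is a functional on $H^{2n-2}(\Autn)$. It determines $\psi$, because $\kappa(\ad(u)y,y^*)=u$ whenever the letters $y,y^*$ do not occur in $u$. Hence $\dim H^{2n-2}(\Autn)\ge\dim I_{n-1}^+$.
\end{proof}

\end{document}
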